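\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\sO}{{\mathcal O}}
\newcommand{\sX}{{\mathcal X}}
\newcommand{\sC}{{\mathcal C}}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\F}{{\mathbb F}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\HH}{{\mathbb H}}
\newcommand{\bM}{{\mathbf M}}
\newcommand{\fo}{{\mathfrak o}}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Spec}{Spec}

\title[Regular nilpotent operators lift to $F$-isocrystals]{Regular nilpotent differential operators of small order lift to $F$-isocrystals}
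\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove a converse to Katz's nilpotence theorem. On the projective line over a finite field, every differential operator of order less than $p$ with regular nilpotent $p$-curvature is the reduction of a Fuchsian connection which has the same rank, the same singular points, rational exponents and a Frobenius structure. No rigidity, genericity or ordinariness is assumed. The proof closes up a Higgs-de Rham flow by running it backwards, and then lifts the closed flow to a possibly ramified coefficient ring.
\end{abstract}
\maketitle

\section{Introduction}

Lan, Sheng, Yang and Zuo \cite{LSYZ1}, and independently Langer \cite{Langer}, showed that a semistable nilpotent Higgs bundle of small rank in characteristic $p$ initiates a Higgs-de Rham flow. The purpose of these flows is to produce crystalline objects from data in characteristic $p$ \cite{LSZ1}. For this, a flow must also be periodic and must lift to characteristic zero. In the other direction, Katz \cite{Katz} showed that Gauss-Manin connections have nilpotent $p$-curvature, and the same holds for the reduction of any connection with a Frobenius structure. One is thus led to ask which nilpotent connections are such reductions. This is an analogue, at a single prime, of the Bombieri-Dwork conjecture.

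We consider differential operators on $\PP^1$ of order $r<p$ whose $p$-curvature $\psi$ is regular nilpotent, that is, $\psi^r=0\neq\psi^{r-1}$. Theorem \ref{main} says that all of them are such reductions. The lifting has rank $r$, has no new singular points, and defines an overconvergent $F$-isocrystal with generic slopes $0,1,\dots,r-1$. Unless the operator factors over the complement of its singular points, the lifting comes from a cusp form on $\mathrm{GL}_r$ (Corollary \ref{cusp}). For $r=2$ it can be taken to be an operator again (Corollary \ref{ordertwo}).

Dwork \cite{Dwork} proved that there are only finitely many nilpotent second order operators with given singular points and exponents. See Beukers \cite{Beukers} for the corresponding $p$-adic problem, and Bouw-Wewers \cite{BW} for a description of these operators by differential forms. The closest earlier lifting theorem is due to Mochizuki \cite{Mo1,Mo2}. He lifts nilpotent indigenous bundles, which is the case $r=2$, under an ordinariness hypothesis, and in \cite{Mo2} he allows long periods. A version for generic curves in terms of flows is given in \cite{LSYZ2}, and deformations of periodic flows are studied in \cite{KYZ}. In higher rank, Frobenius structures have been constructed on rigid connections \cite{Crew,EG}. Theorem \ref{main} applies to every configuration of singular points and to any number of accessory parameters.

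The main idea is to run the flow backwards on an orbifold line, and to leave the orbifold exponents undetermined until the end. A backward step can then be chosen to act on the Higgs field by the Cartier operator, and a suitable iterate of that operator returns us to the starting point (Theorem \ref{closed}). The resulting closed flow may have infinitesimal deformations in characteristic $p$, but it does not move in a family. A count of equations then forces it to lift. This last argument is borrowed from the deformation theory of Galois representations \cite{dJ,KW}.

We do not treat curves of higher genus, or nilpotent $p$-curvature that is not regular. The rational exponents of the lifting are chosen by the proof. We make no claim about geometric origin over a number field.

\section{A closed flow through a regular nilpotent operator}

This section takes place in characteristic $p$. Its result, Theorem \ref{closed}, puts a regular nilpotent operator into a flow which is closed and rigid.

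Throughout the paper, $k$ is a finite field of characteristic $p$, $W=W(k)$, and $2\leq r<p$. We fix a finite set $D\subset\PP^1(k)$ containing $0,1,\infty$. Put $U=\PP^1\setminus D$, $R=\sO(U)$ and $\partial=d/dz$. At a point $c\in D$ we use the parameter $t=z-c$, or $t=1/z$ if $c=\infty$. For a rational $1$-form $\omega$ we write $\nu_c(\omega)=\ord_c(\omega)+1$.

Let $m$ be prime to $p$. For $i\geq0$, let $\sX_i$ be the $m$-th root stack of $\PP^1_W$ along the Teichm\"uller liftings of the points $c^{p^i}$, $c\in D$. We index these points by $D$. Let $X_i$ be the special fibre of $\sX_i$, and let $F:X_i\to X_{i+1}$ be the relative Frobenius $z\mapsto z^p$. If $p^N$ is a power of $|k|$, then $\sX_N=\sX_0$.

A line bundle on $X_i$ has the form $\sO(B)$, where the divisor $B$ has coefficients $B(c)\in\frac1m\Z$ at the marked points and integral coefficients elsewhere. It is generated at $c$ by $t^{-B(c)}$, and its cohomology is that of $\sO(\lfloor B\rfloor)$ on $\PP^1$. A form $t^a\omega$ is regular at $c$ if and only if $a+\nu_c(\omega)>0$. In particular
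\begin{equation}\label{vanish}
H^1(X_i,\sO)=0,\qquad H^0(X_i,\Omega)=0.
\end{equation}
Connections and Higgs fields on these orbifolds have no poles.

The Cartier operator $\sC$ is the $k$-linear operator on $k(z)\,dz$ that satisfies $\sC(g(z^p)\omega)=g(z)\sC(\omega)$, fixes $dz/z$, and kills $z^n\,dz/z$ for $p\nmid n$. One has
\begin{equation}\label{order}
\nu_{c^p}(\sC\omega)\geq\nu_c(\omega)/p .
\end{equation}

We also use the inverse Cartier transform $C^{-1}$ of Ogus-Vologodsky \cite{OV}, in the form given in \cite{LSZ2}. It is an exact equivalence from Higgs sheaves on $X_{i+1}$ with $\theta^{p-1}=0$ to flat sheaves on $X_i$ with $\psi^{p-1}=0$, and it extends Cartier descent. For a local lifting $\sigma$ of $F$, it is given by $F^*E$ with the connection $\nabla^{\rm can}+\frac{d\sigma}{p}(F^*\theta)$, whose $p$-curvature is $-F^*\theta$. The models for two liftings $\sigma,\sigma'$ are glued by $\exp\big(\frac{\sigma'-\sigma}{p}(F^*\theta)\big)$. The construction is \'etale local, so it applies to orbifolds.

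\begin{definition}
Let $L\in R[\partial]$ be monic of order $r$, and let $V_L=R[\partial]/R[\partial]L$ be the associated flat bundle on $U$. We call $L$ \emph{regular nilpotent} if the $p$-curvature $\psi=\partial^p$ of $V_L$ satisfies $\psi^r=0\neq\psi^{r-1}$.
\end{definition}

\begin{remark}
For $r=2$ this means that $\psi$ is nilpotent and nonzero. In any order, it holds for every nilpotent Fuchsian operator having a point where all the exponents coincide. Indeed, on the lattice spanned by the powers of $t\,d/dt$, the residue there is $a+n$ with $a\in\F_p$ and $n$ regular nilpotent. So the logarithmic $p$-curvature takes the value $(a+n)^p-(a+n)=-n$.
\end{remark}

Fix a regular nilpotent $L$. The bundle $V_L$ has two full flags,
\[
H_j=\langle 1,\partial,\dots,\partial^{j-1}\rangle,\qquad K^j=\ker\psi^{r-j}\qquad(0\leq j\leq r).
\]
The $K^j$ are horizontal. They are the only horizontal subbundles, because such a subbundle is stable under $\psi$. Since $1$ is a cyclic vector of $V_L/K^j$, we have $V_L=H_j\oplus K^j$ at the generic point.

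By Cartier descent, $K^{j-1}/K^j$ has a horizontal generator over $U$. Lift it to a rational section $v_j$ of $H_j\cap K^{j-1}$. Then
\begin{equation}\label{phi}
\nabla v_j=\varphi_j\,v_{j+1}\quad(j<r),\qquad\nabla v_r=0,
\end{equation}
for some rational $1$-forms $\varphi_j$. Modulo $K^{j+1}$ we have
\begin{equation}\label{psi}
\psi(v_j)\equiv\partial^{p-1}(\varphi_j/dz)\,v_{j+1}=-F^*(\sC\varphi_j/dz)\,v_{j+1}.
\end{equation}
Hence $\sC\varphi_j$ is nonzero, and it is regular on $F(U)$.

Let $c\in D$ and $\delta=t\,d/dt$. Define $h_j\in k(z)$ by $1=h_1v_1$ and $h_{j+1}=h_j\varphi_j(\delta)$, and put $a_j=\delta h_j/h_j$. Then $(\delta-a_j)(h_jv_j)=h_{j+1}v_{j+1}$. Up to a left factor in $k(z)$, therefore, $L=(\delta-a_r)\cdots(\delta-a_1)$, and this is the only factorization of $L$ of this shape. The values $a_j(c)=\ord_ch_j\bmod p$ are the \emph{exponents} of $L$ at $c$.

Suppose that we are given numbers $\alpha_1(c)<\dots<\alpha_r(c)$ in $\frac1m\Z$ with $\alpha_j(c)\equiv a_j(c)\bmod p$, for each $c\in D$. The local bases
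\[
t^{-\alpha_j(c)}h_jv_j=t^{-\alpha_j(c)}(\delta-a_{j-1})\cdots(\delta-a_1)\qquad(1\leq j\leq r)
\]
extend $V_L$ to a bundle on $X_0$, on which the connection has no poles. We denote this flat bundle by $V_L(\alpha)$. Both flags extend to it, and they are opposite near $D$.

\begin{definition}
A \emph{step} on $X_i$ consists of the following data:
\begin{enumerate}
\item a flat bundle $V$ of rank $r$ with a full flag $0=H_0\subset\dots\subset H_r=V$ such that $\nabla H_j\subset H_{j+1}\otimes\Omega$;
\item a Higgs bundle $E$ with a full flag $E=K^0\supset\dots\supset K^r=0$ such that $\theta K^{j-1}\subset K^j\otimes\Omega$;
\item an isomorphism $\Gr_HV\cong\Gr_KE$ of graded Higgs bundles, matching $H_j/H_{j-1}$ with $K^{j-1}/K^j$.
\end{enumerate}
Let $p^N$ be a power of $|k|$. A \emph{closed flow} of length $N$ consists of steps $(V_i,E_i)$ on $X_i$ and isomorphisms $C^{-1}(E_i)\cong V_{i-1}$ for $1\leq i\leq N$, where $V_0:=V_N$. We put $G_i=\Gr_HV_i$, and we write $K$ also for the horizontal flag that $V_{i-1}$ inherits from $E_i$.
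\end{definition}

This relaxes the notion of a periodic flow in \cite{LSZ1}, where $E_i=G_i$. Note that our index increases against the direction of the flow.

\begin{theorem}\label{closed}
Let $L$ be regular nilpotent, let $q=p^N$ be a sufficiently large power of $|k|$, and let $m=q-1$. There are liftings $\alpha_j(c)\in\frac1m\Z$ of the exponents of $L$, with $0<\alpha_{j+1}(c)-\alpha_j(c)<1$, and a closed flow of length $N$ with $V_0=V_L(\alpha)$, such that:
\begin{enumerate}
\item every $G_i$ has degree zero and has only scalar endomorphisms as a Higgs bundle;
\item if $\kappa/k$ is finite, then in any deformation of the closed flow over $\kappa[[s]]$, every step is a constant deformation.
\end{enumerate}
\end{theorem}

The proof uses three lemmas.

\begin{lemma}\label{back}
Let $V$ be a flat bundle on $X_i$ with a horizontal full flag $K$ such that $K^{j-1}/K^j=(\sO(pB_j),d)$, where the $B_j$ are supported on $D$. Suppose that the rational sections $1$ of these quotients lift to rational sections $v_j$ satisfying \eqref{phi}. Then $V\cong C^{-1}(E)$ for a flagged Higgs bundle $E$ on $X_{i+1}$ with
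\[
\Gr_KE=\Big(\bigoplus_j\sO(B_j),\ (\sC\varphi_j)_j\Big).
\]
\end{lemma}

\begin{proof}
We have $\psi^r=0$, so $V\cong C^{-1}(E)$ for some $E$. By exactness the flag comes from a flag of $E$, and by Cartier descent its quotients are $(\sO(B_j),0)$. The graded Higgs field is found by comparing \eqref{psi} with the local formula $\psi=-F^*\theta$.
\end{proof}

\begin{lemma}\label{normal}
The sections $v_j$ of $V_L$ can be chosen so that, for all $j<r$:
\begin{enumerate}
\item $\nu_c(\varphi_j)\geq2$ for $c\in D\setminus\{0,\infty\}$;
\item $\nu_0(\varphi_j)<0$ and $\nu_\infty(\varphi_j)<0$;
\item $\sC^N\varphi_j=dz/z$ for all large $N$.
\end{enumerate}
\end{lemma}

\begin{proof}
By changing the horizontal generators, we may multiply each $\varphi_j$ independently by $g(z^p)$, where $g$ is any unit on $F(U)$. This multiplies $\sC\varphi_j$ by $g(z)$.

Taking for $g$ a high power of $\prod_{c\neq0,\infty}(z-c^p)$ gives (1). By \eqref{order}, $\sC\varphi_j$ is now regular outside $0$ and $\infty$. So $\sC\varphi_j=P\,dz/z$ with $0\neq P\in k[z,z^{-1}]$.

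Next take $g=(z-1)^{2p^n}=z^{2p^n}-2z^{p^n}+1$ with $n$ large. Since $p$ is odd, the new $P$ has at least three terms. Finally take for $g$ a monomial which turns a term of $P$, other than the lowest and the highest, into the constant $1$. Property (1) is preserved. Now $P$ has terms of both negative and positive degree, so (2) follows from \eqref{order}. The operator $\sC^{N-1}$ kills all the nonconstant terms of $P$ when $N$ is large, which gives (3).
\end{proof}

The last lemma is a form of Dwork's finiteness theorem \cite{Dwork}.

\begin{lemma}\label{finite}
Let $k'$ be a field containing $k$, and let $L'\in(R\otimes_kk')[\partial]$ be monic with nilpotent $p$-curvature. Then $L'$ is defined over the algebraic closure of $k$ in $k'$.
\end{lemma}

\begin{proof}
Write $L'=\partial^r+b_1\partial^{r-1}+\dots+b_r$. Each $b_i$ is a polynomial over $k'$ divided by a polynomial over $k$. Suppose that a coefficient of one of the numerators is transcendental over $k$. Choose a nonarchimedean absolute value on $\overline{k'}$ for which this coefficient has absolute value $>1$, and give $\overline{k'}(z)$ the Gauss norm. There is $\lambda\in\overline{k'}$ with $|\lambda|=\max_i|b_i|^{1/i}>1$.

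In the basis $\lambda^{-i}\partial^i$, the connection is $d/dz+\lambda T$, where $T$ is an integral companion matrix whose reduction is not nilpotent. As $d/dz$ does not increase the Gauss norm, $\lambda^{-p}\psi$ is integral and has the same reduction as $T^p$. Hence $\psi$ is not nilpotent, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{closed}]
\emph{The exponents.} Choose the $v_j$ as in Lemma \ref{normal}. Put $e(c)=\nu_c(dz/z)$, which is $0$ for $c=0,\infty$ and $1$ otherwise. Put $n_j(c)=\nu_c(\varphi_j)-e(c)$, which is negative for $c=0,\infty$ and positive otherwise. Take $q$ so large that $\sC^N\varphi_j=dz/z$ for all $j$, and $m>\sum_j|n_j(c)|$ for all $c$. Then
\[
\varepsilon_j(c):=e(c)-\frac{n_j(c)}{m}=\nu_c(\varphi_j)-\frac{q\,n_j(c)}{m}
\]
lies strictly between $0$ and $1$.

Let $Z$ be the divisor on $U$ of $v_1$, viewed as a rational section of $H_1$. Define
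\[
A_1=-\frac{\deg Z}{m}\,[\infty],\qquad A_{j+1}=A_j-\sum_{c\in D}\frac{n_j(c)}{m}\,[c],
\]
and $\alpha_j(c)=qA_j(c)+\ord_ch_j$. These numbers lift the exponents, and $\alpha_{j+1}(c)-\alpha_j(c)=\varepsilon_j(c)$. The bundle $V_0=V_L(\alpha)$ has the basis $t^{-qA_j(c)}v_j$ at $c$. Therefore $K^{j-1}/K^j=(\sO(qA_j),d)$ in $V_0$.

\emph{The flow.} For $1\leq i\leq N$ put
\[
G_i=\Big(\bigoplus_j\sO(p^{N-i}A_j),\ (\sC^i\varphi_j)_j\Big).
\]
Lemma \ref{back} gives $E_1$ with $C^{-1}(E_1)\cong V_0$ and $\Gr_KE_1=G_1$. Suppose that $E_i$ has been constructed with $\Gr_KE_i=G_i$, and that $i<N$. Each summand of $G_i$ is then a Frobenius pullback and carries the connection $d$. Let $V_i$ be the bundle $G_i$ with the connection $d+\theta$, where $\theta$ is its Higgs field. Let $H_j$ be the sum of the first $j$ summands and $K^j$ the sum of the others. Then $(V_i,E_i)$ is a step. Lemma \ref{back}, applied to $V_i$, gives $E_{i+1}$ with $\Gr_KE_{i+1}=G_{i+1}$. Note that
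\begin{equation}\label{opposite}
V_i=H_j\oplus K^j\quad\text{on all of }X_i\qquad(0<i<N).
\end{equation}

To close the flow we need an isomorphism $\Gr_HV_0\cong G_N$. In $V_0$ we have
\[
H_1=\sO(Z+qA_1)=\sO\big(A_1+Z-(\deg Z)[\infty]\big)\cong\sO(A_1).
\]
The $j$-th component of the Higgs field of $\Gr_HV_0$ has no zero on $U$, and in local bases at $c$ it is a unit times $t^{\varepsilon_j(c)}dt/t$. The same is true of the $j$-th component $dz/z:\sO(A_j)\to\sO(A_{j+1})\otimes\Omega$ in $G_N$. So the two components have the same divisor. By induction on $j$, the isomorphism $H_1\cong\sO(A_1)$ extends to $\Gr_HV_0\cong G_N$.

\emph{Proof of (1).} Put $d_j=\deg(A_1+\dots+A_j)$. In $V_0$ we have $\deg H_j=d_j$ and $\deg(V_0/K^j)=qd_j$. Let $S_j$ be the zero divisor of the determinant of $H_j\to V_0/K^j$. It is supported on $U$, and
\begin{equation}\label{degree}
(q-1)d_j=\deg S_j\geq0,\qquad d_r=0.
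\end{equation}
In particular $\deg G_i=0$.

The homogeneous components of an endomorphism of $G_i$ again commute with $\theta$. Since $\theta$ is generically regular nilpotent, a nonzero homogeneous endomorphism is generically a multiple of $\theta^h$ with $0\leq h<r$. If $h=0$, it is a scalar. If $h>0$, it gives nonzero maps
\[
\sO(p^{N-i}A_j)\longrightarrow\sO(p^{N-i}A_{j+h})\qquad(1\leq j\leq r-h).
\]
Their zero divisors have total degree $-p^{N-i}(d_h+d_{r-h})\leq0$, so these maps are isomorphisms. Then $p^{N-i}(n_1(0)+\dots+n_h(0))/m$ is an integer. This is impossible, since $p\nmid m$ and $-m<n_1(0)+\dots+n_h(0)<0$.

\emph{Proof of (2).} Put $\Lambda=\kappa[[s]]$, and denote the deformed objects by the same letters. They are algebraic over $\Lambda$, by Grothendieck's existence theorem. The graded Higgs fields have nonzero components, so the flags $K$ are still the kernels of the powers of $\theta$ and of $\psi$. By \eqref{vanish}, all deformations of line bundles are constant.

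We first show that $V_0$ is constant. The $j$-th component of the Higgs field of $\Gr_HV_0$ is a section of $\sO\big(\sum_c(\varepsilon_j(c)-\frac1m)[c]\big)\otimes\Lambda$. Since $0<\varepsilon_j(c)<1$, these sections form a free $\Lambda$-module of rank one. So we may identify $\Gr_HV_0$ with the constant deformation.

The generator $1$ of $H_1|_U$ is then annihilated by a monic operator $L'\in(R\otimes\Lambda)[\partial]$ of order $r$, and $V_0|_U=V_{L'}$. This operator reduces to $L$ and has nilpotent $p$-curvature. By Lemma \ref{finite}, $L'=L$. We get $V_0|_U\cong V_L\otimes\Lambda$, compatibly with both flags and with the identification of $\Gr_H$. In a neighbourhood of $D\times\Spec\Lambda$ the flags remain opposite. There $V_0=\bigoplus_jH_j\cap K^{j-1}$, and the summands map isomorphically to the graded pieces of $H$. Hence the isomorphism extends over $D$, and $(V_0,H)$ is constant.

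Now suppose that $V_{i-1}$ is constant. Since $C^{-1}$ is an equivalence, $E_i$ is constant. So are its flag and $\Gr_HV_i\cong\Gr_KE_i$. If $i<N$, then \eqref{opposite} persists over $\Lambda$ and identifies $V_i$ with $\Gr_HV_i$. The connection maps $H_j\cap K^{j-1}$ into $(H_{j+1}\cap K^{j-1})\otimes\Omega$, so it is the sum of $\theta$ and of connections on the summands. The latter are unique by \eqref{vanish}. Thus the $i$-th step is constant.

By induction we reach $i=N$, where $E_N$ and $V_N=V_0$ are both constant. The isomorphism between their gradings differs from the constant one by a scalar, by (1). We absorb this scalar into $V_N$.
\end{proof}

\section{Regular nilpotent operators lift to $F$-isocrystals}

We now lift the flow of Theorem \ref{closed} to characteristic zero. The flags $H$ need not lift. We therefore deform chains of lattices instead, in the manner of the gauges of Fontaine and Jannsen \cite{FJ}.

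Let $\Lambda$ be an Artinian local $W$-algebra. Put $\Sigma=\Lambda[x,y]/(xy-p)$, with $\deg x=1$ and $\deg y=-1$. Each graded piece of $\Sigma$ is free of rank one over $\Lambda$. A \emph{gauge} on $\sX_i\otimes\Lambda$ is a sheaf $\bM$ of graded $\Sigma\otimes_W\sO_{\sX_i}$-modules, with local bases $b_1,\dots,b_r$ such that $\deg b_j=j$, together with a $\Sigma$-linear map $\nabla:\bM\to\bM\otimes\Omega$ of degree one such that
\[
\nabla(gb)=g\nabla b+xb\otimes dg\qquad(g\in\sO_{\sX_i}).
\]
Over a complete local ring, a gauge means a compatible system of gauges over the Artinian quotients. The quotient $M=\bM/(x-1)$ is a flat bundle.

If $p\Lambda=0$, a gauge is the same thing as a step over $\Lambda$. Indeed, $\Sigma=\Lambda[x]\times_\Lambda\Lambda[y]$ in this case. The module $\bM/y$ is the Rees module of a pair $(V,H)$ with $V=M$. The module $\bM/x$ is the Rees module of a pair $(E,K)$. They are glued along $\bM/(x,y)$ by an isomorphism $\Gr_HV\cong\Gr_KE$. Locally $H_j=\langle b_1,\dots,b_j\rangle$ and $K^j=\langle b_{j+1},\dots,b_r\rangle$.

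\begin{lemma}\label{smooth}
In the flow of Theorem \ref{closed}, the flat bundle $V_i$ and the gauge $(V_i,E_i)$ have universal deformation rings $\mathsf A_i$ and $\mathsf B_i$. Both are power series rings over $W$, in the same number $\mu_i$ of variables. Their formation commutes with finite extensions of $k$.
\end{lemma}

\begin{proof}
Let $\bM$ be the gauge $(V_i,E_i)$. Infinitesimal automorphisms, deformations and obstructions are given by $\HH^0$, $\HH^1$ and $\HH^2$ of the complexes
\[
\End(V_i)\to\End(V_i)\otimes\Omega,\qquad\End(\bM)_0\to\End(\bM)_1\otimes\Omega ,
\]
respectively. Here $\End$ is the sheaf of linear endomorphisms and the subscript is the degree. Since $p\nmid r$, each complex is the direct sum of its trace-free part and the de Rham complex of $\sO_{X_i}$.

Filter the first trace-free part by $H$, and the second by the powers of the ideal $(x,y)$. Both filtrations are finite. In both cases the total associated graded complex is the trace-free Higgs complex
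\[
[\theta,\cdot\,]:\End^0(G_i)\longrightarrow\End^0(G_i)\otimes\Omega .
\]
For the gauge, this holds because the graded pieces of $\End(\bM)_n$ are $\End(G_i)_n$ and $x^a\End(G_i)_{n-a}\oplus y^a\End(G_i)_{n+a}$ for $a\geq1$, and because the Leibniz term is divisible by $x$.

The Higgs complex has $\HH^0=0$ by Theorem \ref{closed}(1), and hence $\HH^2=0$ by Serre duality. So both trace-free parts have $\HH^0=\HH^2=0$. Their $\HH^1$ have the same dimension $\mu_i$, since the Euler characteristics agree.

The de Rham complex of $\sO_{X_i}$ has $\HH^0=k$ and $\HH^1=0$. The component of an obstruction in its $\HH^2$ is the obstruction to lifting the determinant. This determinant amounts to a flat line bundle of degree zero, and its deformations are unique. Such a line bundle lifts to $\sX_i$, where its $m$-th power is trivial, so it lifts together with its unique connection. Thus all obstructions vanish. All automorphisms of deformations are scalars, and scalars lift. Schlessinger's criterion now gives the rings. The last assertion holds because the rings are smooth and their tangent spaces commute with extension of $k$.
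\end{proof}

Let $M$ be a flat bundle on the formal completion of $\sX_i$ over a $p$-torsion-free complete local $W$-algebra. Its pullbacks by the local liftings $\sigma$ of $F$ glue to a flat bundle $F^*M$ on $\sX_{i-1}$. If $u$ is a local coordinate and $w=(\sigma'(u)-\sigma(u))/p$, the gluing is given by the Taylor series
\begin{equation}\label{taylor}
\sigma'^*(b)\longmapsto\sum_{n\geq0}w^n\,\sigma^*\Big(\frac{p^n}{n!}\nabla_{d/du}^nb\Big),
\end{equation}
which converges because $p$ is odd. The next lemma adapts the divided Frobenius pullback of \cite{Faltings,LSZ1}.

\begin{lemma}\label{Phi}
Let $\bM$ be a gauge on $\sX_i$ over a power series ring over $W$. There is a flat bundle $\Phi(\bM)$ on $\sX_{i-1}$ with a horizontal map $f:F^*M\to\Phi(\bM)$ such that:
\begin{enumerate}
\item if $\bM/p$ is the step $(V,E)$, then $\Phi(\bM)/p=C^{-1}(E)$;
\item in the local bases induced by $b_1,\dots,b_r$, the matrix of $f$ is $\operatorname{diag}(p^{r-1},\dots,p,1)$.
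\end{enumerate}
\end{lemma}

\begin{proof}
Put $\tilde E=\bM/(y-1)$. Send a homogeneous section $b$ of degree $n$ to $p^{n-1}b\in M[1/p]$. This identifies $\tilde E$ with the lattice spanned by the $p^{j-1}b_j$, and it identifies the operator on $\tilde E$ with $p\nabla$. Thus
\[
p^{r-1}M\subset\tilde E\subset M,\qquad(\tilde E,p\nabla)\bmod p=(E,\theta).
\]
Since $p$ divides $d\sigma$, the lattice $\sigma^*\tilde E\subset\sigma^*M$ is stable under the connection. Modulo $p$, its connection is $\nabla^{\rm can}+\frac{d\sigma}p(F^*\theta)$.

Consider \eqref{taylor} for $b\in\tilde E$. The terms with $n<r$ lie in $\sigma^*\tilde E$ and reduce to $w^nF^*(\theta_{d/du}^nb)/n!$. For $n\geq r$ we have $p^n\nabla^n_{d/du}\tilde E\subset p^nM\subset p^{n-r+1}\tilde E$. Moreover $v_p(n!)\leq n-r$: this is clear for $n<p$, and for $n\geq p$ we have $v_p(n!)\leq\frac{n-1}{p-1}\leq n-p+1$. So the terms with $n\geq r$ lie in $p\,\sigma^*\tilde E$.

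The lattices $\sigma^*\tilde E$ therefore glue to a flat bundle $\Phi(\bM)\subset F^*M$ satisfying (1). Take $f$ to be multiplication by $p^{r-1}$.
\end{proof}

Let $\fo$ be the ring of integers of a finite extension of $W[1/p]$. The direct image on $\PP^1_\fo$ of a flat bundle $M$ on $\sX_0\otimes\fo$ is a Fuchsian connection. Its poles lie at the liftings of $D$, and its local monodromies have order dividing $m$. A \emph{Frobenius structure} for $q$ is a horizontal isomorphism between $M$ and its pullback by $z\mapsto z^q$, defined on a strict neighbourhood of the tube of $U$. Such a structure makes $M$ an overconvergent $F$-isocrystal on $U\otimes\F_q$. We normalize slopes by $v(q)=1$.

\begin{theorem}\label{main}
Let $L\in R[\partial]$ be a regular nilpotent operator of order $r<p$, and let $q$ and $\alpha$ be as in Theorem \ref{closed}. There are a ring $\fo$ as above and a flat bundle $M$ of rank $r$ on $\sX_0\otimes\fo$ such that:
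\begin{enumerate}
\item the reduction of $M$ modulo the maximal ideal of $\fo$ is $V_L(\alpha)$;
\item $M$ has a Frobenius structure for $q$;
\item the generic slopes of this Frobenius structure are $0,1,\dots,r-1$;
\item $M$ is absolutely irreducible as an overconvergent isocrystal, unless $L$ is a product of two monic operators of positive order in $R[\partial]$.
\end{enumerate}
\end{theorem}

\begin{proof}
Let $\bM_i$ be the universal gauge over $\mathsf B_i$, with flat bundle $M_i$, where $i$ is read modulo $N$. Put $\mathsf B=\mathsf B_1\hat\otimes_W\cdots\hat\otimes_W\mathsf B_N$. By Lemma \ref{Phi}, $M_i$ and $\Phi(\bM_{i+1})$ are both deformations of $V_i$, so they give two homomorphisms $\mathsf A_i\to\mathsf B$. Let $\mathsf R$ be the largest quotient of $\mathsf B$ on which the two agree for all $i$. By Lemma \ref{smooth}, $\mathsf B$ has dimension $1+\sum\mu_i$, and $\mathsf R$ is defined by $\sum\mu_i$ equations in its maximal ideal. Hence $\dim\mathsf R\geq1$.

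On the other hand, $\mathsf R/p$ is Artinian. Otherwise there would be a local homomorphism $\mathsf R/p\to\kappa[[s]]$, with $\kappa/k$ finite, whose image is not contained in $\kappa$. By Lemma \ref{Phi}(1), it defines a deformation of the closed flow. By Theorem \ref{closed}(2), each step of this deformation is constant. So each $\mathsf B_i$ maps into $\kappa$, a contradiction.

It follows that $\mathsf R$ is finite over $W$ and that $\mathsf R[1/p]\neq0$. Choose a homomorphism from $\mathsf R$ to a ring $\fo$ containing $W(\F_q)$. We obtain flat bundles $M_i$ on $\sX_i\otimes\fo$, which are algebraic by Grothendieck's existence theorem. On the formal completions we obtain horizontal maps
\[
f_i:F^*M_i\longrightarrow M_{i-1}\qquad(1\leq i\leq N),
\]
which become isomorphisms after inverting $p$. Put $M=M_0=M_N$. Then (1) holds.

\emph{Proof of (2).} Express $f_i$ by means of $\sigma(z)=z^p$. This is a lifting of $F$ on the orbifold away from $D\setminus\{0,\infty\}$. At one of the remaining points $c$, use on $\sX_{i-1}$ and $\sX_i$ the parameters $t$ centred at the marked points. The lifting $\sigma_c(t)=t^p$ extends to the orbifold, so in terms of $\sigma_c$ the map $f_i$ and its inverse are analytic on the whole punctured residue disc.

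One passes from $\sigma_c$ to $\sigma$ by \eqref{taylor} with $u=t$. The operators $t^n\nabla^n_{d/dt}$ preserve the direct image of $M_i$ on $\PP^1_\fo$. So on the circle $|t|=\rho$, the $n$-th term is bounded by $|p^n/n!|\rho^{-pn}$. The series and its inverse therefore converge when $\rho$ is close to $1$. Hence $f_i:\sigma^*M_i\to M_{i-1}$ is an isomorphism on a strict neighbourhood. The composite of the pullbacks of $f_1,\dots,f_N$ is a Frobenius structure $(\sigma^N)^*M\to M$.

\emph{Proof of (3).} Let $1\leq h\leq r$. By Lemma \ref{Phi}(2), the map $p^{-h(h-1)/2}\bigwedge^hf_i$ is integral, and its reduction is the composite
\[
\textstyle\bigwedge^hF^*V_i\twoheadrightarrow F^*\det(V_i/H_{r-h})\cong\det K^{r-h}\hookrightarrow\bigwedge^hV_{i-1}.
\]
Take a point of $U$ outside the divisors $S_j$. At this point the flags $H$ and $K$ of $V_0$ are opposite. The flags of the other $V_i$ are opposite everywhere, by \eqref{opposite}. So all successive composites of the above maps are nonzero at this point. The smallest slope of $\bigwedge^hM$ there is thus $h(h-1)/2$. As this holds for every $h$, the slopes are $0,1,\dots,r-1$.

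\emph{Proof of (4).} Suppose that, after enlarging $\fo$, there is a subisocrystal of rank $r-j$ with $0<j<r$. By the Frobenius structure, $M$ has a basis of horizontal sections on the residue disc of each orbifold chart (Dwork's trick). Near the boundary of such a disc, the subisocrystal is spanned by horizontal sections, so it extends across the disc. By GAGA it is an algebraic horizontal subbundle of $M[1/p]$. It has degree zero, because it carries a connection in characteristic zero.

Its intersection with $M$ reduces to a horizontal subsheaf of $V_0$ of rank $r-j$ and degree zero. This subsheaf lies in $K^j$, which has degree $-qd_j$. So $S_j=0$ by \eqref{degree}. Then $V_L/K^j$ has the basis $1,\partial,\dots,\partial^{j-1}$ over $R$. The annihilator of $1$ in this quotient is generated by a monic right factor of $L$ of order $j$ in $R[\partial]$.
\end{proof}

We end with two consequences. The first places $L$ in the Langlands correspondence.

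\begin{corollary}\label{cusp}
Let $L$ be regular nilpotent of order $r<p$, and suppose that $L$ is not a product of two monic operators of positive order in $R[\partial]$. Then $V_L(\alpha)$ is the reduction of the connection underlying the $F$-isocrystal of a cuspidal automorphic representation of $\mathrm{GL}_r$ over $\F_q(z)$ that is unramified outside $D$.
\end{corollary}

\begin{proof}
The connection $(\det M)^{\otimes m}$ is trivial. After multiplying the Frobenius structure by a constant, we may therefore assume that $\det M$ has finite order. By Abe's theorem \cite{Abe}, every absolutely irreducible overconvergent $F$-isocrystal of rank $r$ on $U\otimes\F_q$ with determinant of finite order corresponds to such a representation. Now apply Theorem \ref{main}.
\end{proof}

By Lafforgue \cite{Lafforgue}, the $\ell$-adic companions of $M$ are then pure and occur in the cohomology of moduli stacks of shtukas. In this sense $L$ is of geometric origin.

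In order two, the Hodge flag can be lifted as well, after moving the singular points within their residue discs. The argument is the one used for indigenous bundles in \cite{Mo1}.

\begin{corollary}\label{ordertwo}
Let $p$ be odd, and let $L\in R[\partial]$ be monic of order two with nonzero nilpotent $p$-curvature. There are a lifting $\tilde D\subset\PP^1(\fo)$ of $D$ and a monic second order operator $\tilde L$ on $\PP^1_\fo\setminus\tilde D$ which reduces to $L$, is Fuchsian with the rational exponents $\alpha_1(c),\alpha_2(c)$, and has a Frobenius structure.
\end{corollary}

\begin{proof}
Let $M$ be as in Theorem \ref{main}, and let $\pi$ be a uniformizer of $\fo$. Write $X$ for the special fibre of $\sX_0\otimes\fo$. The gauge $\bM_N$ provides a lifting of $H_1$ to $M/p$.

Move the marked points other than $0,1,\infty$ by multiples of $p$, and call the new orbifold $\sX'$. Locally $\sX'$ is isomorphic to $\sX_0\otimes\fo$, by maps which are the identity modulo $p$. The pullbacks of $M$ glue by \eqref{taylor} to a flat bundle $M'$ on $\sX'$, with $M'/p=M/p$. The estimate in the proof of Theorem \ref{main}(2) shows that $M'$ and $M$ are isomorphic on a strict neighbourhood of the tube of $U$. So $M'$ has a Frobenius structure.

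Suppose that $H_1$ has been lifted to $M'/\pi^n$, where $p$ divides $\pi^n$. The obstruction to lifting it further lies in $H^1(X,\Hom(H_1,V_0/H_1))$. Moving the points by multiples of $\pi^n$ changes $\sX'$ modulo $\pi^{n+1}$ by a class
\[
\xi\in H^1(X,T_X)=H^1(\PP^1,T(-D)),
\]
and every class occurs. It changes the gluing of $M'$ by $1+\pi^n\nabla_\xi$, since the higher Taylor terms vanish modulo $\pi^{n+1}$. Hence it changes the obstruction by $\pm\theta(\xi)$. The map $\theta:T_X\to\Hom(H_1,V_0/H_1)$ has torsion cokernel, so it is surjective on $H^1$. The obstruction can therefore be removed.

In the limit we obtain $\tilde D$ and a line subbundle $\tilde H_1\subset M'$ lifting $H_1$. By \eqref{vanish}, we have $\tilde H_1\cong\sO(\sum\alpha_1(c)[\tilde c])$ and $M'/\tilde H_1\cong\sO(\sum\alpha_2(c)[\tilde c]+B)$, where $B$ is a fixed integral divisor supported on $\tilde D$. As in the proof of Theorem \ref{closed}(2), the Higgs field generates a module of sections of rank one. So it has no zero outside $\tilde D$, and it is a unit times $t^{\varepsilon_1(c)}dt/t$ at $\tilde c$. The section $1$ of $\tilde H_1$ is thus a cyclic vector on $\PP^1_\fo\setminus\tilde D$. Its monic annihilator $\tilde L$ reduces to $L$, and has the exponents $\alpha_1(c)$ and $\alpha_1(c)+\varepsilon_1(c)=\alpha_2(c)$.
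\end{proof}

\end{document}
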